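\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Cc}{\mathcal C}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\cg}{cov.gon}
\DeclareMathOperator{\cdeg}{cov.deg}
\DeclareMathOperator{\cgen}{cov.genus}
\DeclareMathOperator{\corr}{corr.deg}
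\DeclareMathOperator{\mfd}{mfd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Slicing pencils on smooth complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every smooth complete intersection of dimension $n$ and degrees $d_1\le\dots\le d_r$ has covering gonality at least $(d_1-n)d_2\cdots d_r$ when $d_1$ is large, and at least $1/\mathrm e$ times this number in all degrees. We determine asymptotically the degree of irrationality of every smooth complete intersection in a fixed variety. We also prove the conjectures of Lazarsfeld and Martin on the joint covering gonality and genus of very general hypersurfaces, with sharp constants. The proofs rest on an inequality between the degree of a curve and the slopes of its normal bundle, and on a slicing theorem describing the case of near equality.
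\end{abstract}

\section{Introduction}

In \cite{BDELU}, Bastianelli, De Poi, Ein, Lazarsfeld and Ullery study two measures of irrationality of a complex projective variety $X$ of dimension $n$. The \emph{degree of irrationality} $\irr(X)$ is the least degree of a dominant map $X\dra\PP^n$. The \emph{covering gonality} $\cg(X)\le\irr(X)$ is the least gonality of an irreducible curve through a very general point of $X$. If $X$ is embedded in projective space, the least degree of such a curve is the \emph{covering degree} $\cdeg(X)$.

For complete intersections there are two basic results.

\begin{theorem}[{\cite[Exercise 4.12]{Laz}, \cite[Theorem A]{BDELU}}]\label{old}
A smooth complete intersection curve of degrees $d_1\le\dots\le d_r$ has gonality at least $(d_1-1)d_2\cdots d_r$. A smooth hypersurface of dimension $n$ and degree $d$ has covering gonality at least $d-n$.
\end{theorem}

Problem 4.1 of \cite{BDELU} asks for bounds that are multiplicative in the degrees, in all dimensions and codimensions. After work of Chen \cite{Chen} and of Levinson, Stapleton and Ullery \cite{LSU}, this was solved for \emph{general} $X$ by Chen, Church and Zhao \cite{CCZ}, who proved
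\[
\cg(X)>\big(d_1-2(n+1)\sqrt{d_1}\big)(d_2-n+1)\cdots(d_r-n+1)
\]
when all $d_j\ge n$. They use a degeneration, which gives no information about a given smooth $X$. Banerjee \cite{Ban} avoids generality assumptions by lifting correspondences through a flag of smooth complete intersections, but needs the degrees to be \emph{unbalanced}: each must be much larger than the previous one. For an arbitrary smooth $X$ with $n,r\ge 2$ and comparable degrees, the best bound we know of in the literature is the additive one, $\cg(X)\ge\sum d_j-n-r+1$.

Our first result needs neither assumption. Here $\mathrm e=2.718\ldots$

\begin{theorem}\label{smooth}
Let $X\subseteq\PP^{n+r}$ be any smooth complete intersection of dimension $n\ge1$ and degrees $d_1\le\dots\le d_r$. Then:
\begin{enumerate}
\item $\cdeg(X)\ge(d_1-n+1)\,d_2\cdots d_r$.
\item $\cg(X)\ge \mathrm e^{-1}(d_1-n)\,d_2\cdots d_r$.
\item If $d_1\ge d_0(n,r)$, then $\cg(X)\ge(d_1-n)\,d_2\cdots d_r$.
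\end{enumerate}
\end{theorem}

The bound in (3) specializes to both bounds of Theorem \ref{old}, and it is attained when $n\le3$. We do not know whether (3) holds in all degrees, and we do not compute $d_0$.

We can also replace projective space by any smooth $M\subseteq\PP^N$ of dimension $n+r$. Following \cite{LSU}, let $\mfd_r(M)$ be the least degree of the closure of a general fiber of a dominant map $M\dra\PP^n$.

\begin{theorem}\label{irr}
Let $\epsilon>0$, and suppose that $d_1,\dots,d_r\ge d_0(M,\epsilon)$. Then every smooth complete intersection $X\subseteq M$ of degrees $d_1,\dots,d_r$ satisfies
\[
(1-\epsilon)\mfd_r(M)\,d_1\cdots d_r\ \le\ \irr(X)\ \le\ \mfd_r(M)\,d_1\cdots d_r .
\]
\end{theorem}

For $r=1$ this follows from \cite[Theorem A]{LSU}.

We turn to measures of association. Given varieties $X_1,\dots,X_s$, consider families of curves that map dominantly to each $X_i$, in such a way that no $X_i$ contracts the general member. The \emph{joint covering gonality} $\cg(X_1,\dots,X_s)$ and the \emph{joint covering genus} $\cgen(X_1,\dots,X_s)$ are the least gonality and the least genus of the general member of such a family. For two varieties of the same dimension these are the invariants introduced by Lazarsfeld and Martin \cite[\S1]{LM}. For very general hypersurfaces $X,X'\subseteq\PP^{n+1}$ of degrees $d,d'$, they prove that $\cg(X,X')\ge d+d'-3n-2$, and they bound the genus from below by roughly $(d^2+d'^2)/2$. Hiault \cite{Hi} adapts their argument to hypersurfaces in products of projective spaces. Lazarsfeld and Martin expect much more:

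\begin{conjecture}[{\cite[Introduction]{LM}}]\label{conj}
The joint covering gonality of $X$ and $X'$ grows multiplicatively in $d$ and $d'$, and their joint covering genus is close to the elementary upper bound, which is asymptotic to $dd'(d+d')/2$.
\end{conjecture}

We prove both statements, for any number of complete intersections.

\begin{theorem}\label{joint}
For $1\le i\le s$ let $X_i\subseteq\PP^{N_i}$ be a smooth complete intersection of positive dimension and degrees $d_{ij}$. Assume either that $(X_1,\dots,X_s)$ is very general, or that $X_1$ is arbitrary and $(X_2,\dots,X_s)$ is very general. Put $D=\prod_{i,j}d_{ij}$. Then $\cg(X_1,\dots,X_s)\ge cD$ for some $c>0$ depending only on the $N_i$, and
\[
\cg(X_1,\dots,X_s)\approx D,\qquad \cgen(X_1,\dots,X_s)\approx\frac D2\sum_{i,j}d_{ij}.
\]
\end{theorem}

\begin{remark}
We write $a\approx b$ if $a/b\to1$ as the smallest of the degrees tends to infinity, with the ambient varieties fixed. There is no condition on the ratios of the degrees. We write $a\lesssim b$ or $a=O(b)$ if $a$ is bounded by a constant times $b$, where the constant depends only on the ambient varieties and on any constants already fixed.
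\end{remark}

The papers \cite{Ban} and \cite{LSU} study the fibers of a map through the Cayley--Bacharach condition. We study instead the graph of a pencil $C\to\PP^1$, as a curve in $\PP^N\times\PP^1$. Each equation of $X$ forces a large Harder--Narasimhan slope in the normal bundle of the graph, and a count of sections bounds the \emph{product} of the slopes. When this bound is sharp up to a constant, the graph has equations whose degrees match the slopes. The equations of low degree then cut out a variety of which the graph is a slice.

Several ingredients are borrowed. Counting sections by their order of vanishing along a curve with positive normal bundle goes back to Hartshorne \cite{Har}. It is combined with slopes by Bogomolov and McQuillan \cite{BM} and Bost \cite{Bost}, and in a Diophantine setting by Faltings and W\"ustholz \cite{FW}. The passage from divisors of high multiplicity to equations of low degree follows Esnault and Viehweg \cite{EV}. Lemma \ref{pos} is a form of the method of Ein and Voisin \cite{Ein,Voi}, which is also used in \cite{LM}. The ramification estimate in Section \ref{exact} refines one from \cite{BDELU}, and Section \ref{secirr} follows the outline of the case $r=1$ in \cite{LSU}.

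\subsection{Organisation}
\begin{enumerate}
\item Section \ref{defs} states the three results on which the paper rests: the slope inequality (Theorem \ref{vol}), a multiplicative lower bound (Theorem \ref{lower}) and the slicing theorem (Theorem \ref{slice}).
\item Sections \ref{secsmooth}--\ref{secjoint} deduce Theorems \ref{smooth}, \ref{irr} and \ref{joint} from them.
\item Section \ref{examples} contains examples and applications.
\item Section \ref{secvol} proves the slope inequality and a converse to it.
\item Section \ref{secslice} proves Theorems \ref{lower} and \ref{slice}.
\item Section \ref{hyp} comments on the hypotheses.
\end{enumerate}

\section{The main definitions}\label{defs}

We work over $\mathbb C$. The letter $C$ denotes a smooth connected projective curve. Given a map from $C$ to a variety, we write $L\cdot C$ for the degree of the pullback of $L$.

\subsection{Slopes and normal bundles}
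For a bundle $E$ of rank $m$ on $C$, let $\mu_1(E)\le\dots\le\mu_m(E)$ be the slopes of the graded pieces of its Harder--Narasimhan filtration, each repeated according to its rank. We use the following standard facts.
\begin{enumerate}
\item[(S1)] If $E'\to E$ is generically surjective, then $\mu_1(E)\ge\mu_1(E')$. If it is injective with cokernel of finite length $\ell$, then $\mu_i(E)-\ell\le\mu_i(E')\le\mu_i(E)$ for all $i$.
\item[(S2)] A quotient bundle of $E$ of rank $q$ has degree at least $\mu_1(E)+\dots+\mu_q(E)$. If $E$ is filtered by subbundles, this sum is at least the sum of the $q$ smallest slopes of the associated graded bundle.
\item[(S3)] The Harder--Narasimhan filtration of $\Sym^jE$ is induced by that of $E$. Its slopes are the numbers $\alpha\cdot\mu=\sum\alpha_i\mu_i(E)$, for $\alpha\in\mathbb N^m$ with $|\alpha|=j$.
\item[(S4)] A subsheaf of rank $q$ of a semistable bundle of slope $\mu$ has $h^0=0$ if $\mu<0$, and $h^0\le q(\mu+1)$ if $\mu\ge0$.
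\end{enumerate}

Let $f\colon C\to W$ be a nonconstant map to a smooth variety. Its \emph{normal bundle} $N_{C/W}$ is the quotient of $f^*T_W$ by the saturation of the image of $T_C$. If $f$ lands in a smooth subvariety $X\subseteq W$, there is an exact sequence
\begin{equation}\label{seq1}
0\to N_{C/X}\to N_{C/W}\to f^*N_{X/W}\to0 .
\end{equation}
A \emph{pencil} is a nonconstant map $\pi\colon C\to\PP^1$. For the map $(f,\pi)$ there is an exact sequence
\begin{equation}\label{seq2}
0\to\Lambda\to N_{C/W\times\PP^1}\to N_{C/W}\to0,
\end{equation}
where $\Lambda$ is a line bundle containing $\pi^*T_{\PP^1}$. In particular $\deg\Lambda>0$.

Now suppose that $W$ is projective and that $f$ is birational onto its image $Z$. Let $g_1,\dots,g_q$ be sections of line bundles $G_1,\dots,G_q$ that vanish on $Z$. We call them \emph{independent along $Z$} if
\[
(dg_1,\dots,dg_q)\colon N_{C/W}\to\textstyle\bigoplus_l f^*G_l
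\]
is generically surjective. In that case their zero scheme is smooth at the general point of $Z$. Let $S$ be its component containing $Z$. Let $N_S$ be the kernel of the displayed map, and let $\ell$ be the length of its cokernel. We allow $q=0$, when $S=W$, $N_S=N_{C/W}$ and $\ell=0$.

\begin{theorem}[The slope inequality]\label{vol}
Suppose that $\dim S=m+1\ge2$ and $\mu_1(N_S)>\ell$. Then every nef $\mathbb R$-divisor $L$ on $W$ satisfies
\[
(L^{m+1}\cdot S)\prod_{i=1}^m\big(\mu_i(N_S)-\ell\big)\ \le\ (L\cdot C)^{m+1}.
\]
\end{theorem}

Taking $S=W=\PP^{m+1}$ gives, for a curve of degree $\delta$,
\begin{equation}\label{degprod}
\delta\ \ge\ \prod_{i=1}^m\frac{\mu_i(N_{C/\PP^{m+1}})}{\delta}.
\end{equation}
Equality holds for smooth complete intersection curves.

\subsection{Admissible curves}
Fix smooth projective varieties $M_i\subseteq P_i=\PP^{N_i}$ for $1\le i\le s$, with hyperplane classes $H_i$. Fix an integer $c_0\ge1$ such that each $T_{M_i}(c_0)$ is globally generated and the ideal of each $M_i$ is generated in degrees at most $c_0$. Let $X_i\subseteq M_i$ be a smooth complete intersection of positive dimension, cut out by forms $F_{ij}$ of degrees $d_{i1}\le\dots\le d_{ir_i}$, with $r_i\ge1$. Put
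\[
D_i=\prod_jd_{ij},\qquad D=\prod_iD_i,\qquad d=\min_{i,j}d_{ij}.
\]
We always assume one of the following:
\begin{enumerate}
\item[(a)] the tuple $(X_1,\dots,X_s)$ is very general;
\item[(b)] $X_1$ is arbitrary, and $(X_2,\dots,X_s)$ is very general, in a sense that may depend on $X_1$.
\end{enumerate}
When $s=1$, case (b) imposes no condition, and we then drop the index $i$. For $I\subseteq\{1,\dots,s\}$ write $X_I=\prod_{i\in I}X_i$, and define $P_I$ likewise. For a map $f=(f_i)\colon C\to X_I$ put $\delta_i=H_i\cdot C$.

\begin{lemma}\label{pos}
There is a countable union $\Sigma$ of proper closed subvarieties of $X_1$, empty in case (a), with the following property. Let $I\ne\emptyset$ and let $f\colon C\to X_I$ have all $f_i$ nonconstant. If $1\in I$, assume that $f_1(C)\not\subseteq\Sigma$. Then all slopes of $N_{C/X_I}$ are at least $-c_0\max_{i\in I}\delta_i$. In case (b), if $I=\{1\}$ they are nonnegative.
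\end{lemma}

\begin{proof}
Write $X_I=X_0\times X'$, where $X'$ is the product of the very general factors and $X_0$ is $X_1$ or a point. Let $U$ be the space of equations of the factors of $X'$, let $\Xc'\to U$ be the universal smooth family, and put $\Xc=X_0\times\Xc'$.

The universal family for the $i$-th factor is open in the total space of $\bigoplus_jK_{d_{ij}}$ over $M_i$, where $K_a$ is the kernel of $H^0(P_i,\OO(a))\otimes\OO\to\OO(a)$. The bundle $K_a(1)$ is globally generated. Hence the pullback of $T_{\Xc'}$ to $C$ has slopes at least $-c_0\max\delta_i$.

Nonconstant maps from curves to the fibers of $\Xc\to U$ form countably many families $\Cc\to T$, with $T$ smooth and with compatible maps $T\to U$ and $\Cc\to\Xc$. For each family, the critical values of $\Cc\to X_0\times U$ lie in a proper closed subset. Choose $u\in U$ very general, and let $\Sigma$ contain the fibers of these subsets over $u$.

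Our curve is then a fiber $C_t$ of a family for which $\Cc\to X_0\times U$ is a submersion at some point of $C_t$. The family gives a map $T_tT\otimes\OO_C\to N_{C/\Xc}$. Since $T_tT\to T_uU$ is onto, the sequence
\[
0\to N_{C/X_I}\to N_{C/\Xc}\to T_uU\otimes\OO_C\to0
\]
splits. So $N_{C/X_I}$ is a quotient of $N_{C/\Xc}$. Since $\Cc\to X_0$ is a submersion at a point of $C$, the map $(T_tT\otimes\OO_C)\oplus f^*T_{\Xc'}\to N_{C/\Xc}$ is generically surjective. Now apply (S1).
\end{proof}

\begin{definition}
A map $f\colon C\to X_1\times\dots\times X_s$ is \emph{admissible} if every $f_i$ is nonconstant and $f_1(C)\not\subseteq\Sigma$.
\end{definition}

The very general member of a joint covering family is admissible. A linear projection shows that $\delta_i\ge\gon(C)$ for every $i$.

\subsection{Slicing}
Let $H_0$ be the class of a fiber of the projection to $\PP^1$.

\begin{theorem}\label{lower}
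If $f$ is admissible, then $\gon(C)\gtrsim D$.
\end{theorem}

\begin{theorem}[The slicing theorem]\label{slice}
Fix $B,\epsilon>0$, and let $d$ be large in terms of $B$, $\epsilon$ and the $M_i$. Let $f$ be admissible. Let $\pi$ be a pencil of degree $k\le BD$ such that $(f,\pi)$ is birational onto its image $Z$. Choose $h$ with $\delta_h$ maximal. Then there is an irreducible variety
\[
Z\subseteq S\subseteq\Big(\prod_{i\ne h}X_i\Big)\times M_h\times\PP^1
\]
of dimension $r_h+1$ with the following properties.
\begin{enumerate}
\item At a general point of $Z$, the variety $S$ is smooth and the forms $F_{hj}$ cut out $Z$ on it transversally.
\item The integer $k'=(H_h^{r_h}\cdot H_0\cdot S)$ satisfies $k\le k'D_h\le(1+\epsilon)k$.
\end{enumerate}
\end{theorem}

Cutting $S$ with the $F_{hj}$ one at a time and keeping the component through $Z$, we see that (1) implies
\begin{equation}\label{bez}
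L\cdot C\ \le\ D_h\,(H_h^{r_h}\cdot L\cdot S)\qquad\text{for every nef }L.
\end{equation}

For $s=1$ the theorem says the following. A general fiber $\Gamma$ of $\pi$ lies on a reduced variety $V\subseteq M$ of pure dimension $r$ and degree $k'$. At each point of $\Gamma$, the variety $V$ is smooth and transversal to $X$. Moreover $\Gamma$ contains nearly all of the $k'D$ intersection points that B\'ezout's theorem allows.

We also need a standard form of that theorem.

\begin{lemma}\label{bezout}
Let $s=1$ and let $V\subseteq M$ be irreducible. The components of $V\cap X$ of codimension $c$ in $V$ have total degree at most $d_{r-c+1}\cdots d_r\deg V$. For $c<r$ this is at most $(D/d_1)\deg V$.
\end{lemma}

\begin{proof}
Replace each $F_j$ by $F_j+\sum_{i<j}A_{ij}F_i$ with general forms $A_{ij}$. Cut $V$ successively with $F_r,F_{r-1},\dots$, at each stage setting aside the components contained in $X$. All the remaining intersections are proper.
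\end{proof}

\section{Proof of Theorem \ref{smooth}}\label{secsmooth}

Here $s=1$, we are in case (b), and $M=\PP^N$ with $N=n+r$.

\subsection{The bounds in all degrees}
\begin{lemma}\label{abel}
Let $0<w_1\le\dots\le w_m$ and $x_1,\dots,x_m>0$. If $\sum_{i\le q}x_i\le\sum_{i\le q}w_i$ for every $q$, then $\prod x_i\le\prod w_i$.
\end{lemma}

\begin{proof}
We have $\sum\log(x_i/w_i)\le\sum(x_i-w_i)/w_i$. The right side is nonpositive by summation by parts, because $1/w_i$ is positive and nonincreasing.
\end{proof}

Let $f\colon C\to X$ be the normalization of a curve of degree $\delta$ not contained in $\Sigma$, and let $\pi$ be a pencil of degree $k$ on $C$. Let $E$ be either $N_{C/\PP^N}$ or $N_{C/\PP^N\times\PP^1}$. Its rank is $a+r$, where $a=n-1$ in the first case and $a=n$ in the second. Put $w_i=\mu_i(E)/\delta$.

In both cases $f^*T_{\PP^N}\to E$ is generically surjective, so $w_1\ge1$. By \eqref{seq1}, \eqref{seq2} and Lemma \ref{pos}, $E$ is an extension of $\bigoplus f^*\OO(d_j)$ by a bundle of rank $a$ with nonnegative slopes. So (S2) gives
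\begin{equation}\label{partial}
w_1+\dots+w_{a+j}\ \ge\ d_1+\dots+d_j\qquad(1\le j\le r).
\end{equation}
We may assume that $d_1>a$, since otherwise there is nothing to prove. Lemma \ref{abel} with $x=(1,\dots,1,d_1-a,d_2,\dots,d_r)$ gives
\[
\textstyle\prod w_i\ge(d_1-a)\,d_2\cdots d_r .
\]
In the first case, \eqref{degprod} now proves part (1).

In the second case, apply Theorem \ref{vol} on $\PP^N\times\PP^1$ with $L=H+\frac{\delta}{Nk}H_0$. We have $L^{N+1}=\frac{(N+1)\delta}{Nk}$ and $L\cdot C=(1+\frac1N)\delta$. Therefore
\begin{equation}\label{econst}
\textstyle\prod w_i\le(1+\frac1N)^Nk<\mathrm e\,k .
\end{equation}
This proves part (2).

\subsection{The bound in large degree}\label{exact}
Let $k=\cg(X)$. Linear sections show that $k\le D$. After a base change, there are a covering family over a base $T_0$ of dimension $n-1$ and pencils of degree $k$ on its members. Their graphs form an irreducible variety $Z\subseteq X\times T$ of dimension $n$, where $T=T_0\times\PP^1$. It dominates $X$ and has degree $k$ over $T$. We shrink $T$ to smooth dense open subsets as needed. Let $\Gamma_t\subseteq X$ be the fiber of $Z$ over $t$.

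Apply Theorem \ref{slice} with $B=1$ and $\epsilon=1/10$ to the very general member of the family. We get $k'=1$ and $D-k\le k/10$. So $\Gamma_t$ lies on an $r$-plane $V_t$ that is transversal to $X$ at each of its points. By Lemma \ref{bezout} the set $\Gamma_t$ lies on no smaller plane, so $V_t$ is its span. The planes $V_t$ therefore form a $\PP^r$-bundle $\Vc\to T$ containing $Z$. By transversality, the natural map $\rho\colon\Vc\to\PP^N$ is \'etale at the general point of $Z$.

Choose the equations generally, as in the proof of Lemma \ref{bezout}. Then $Y=\{F_2=\dots=F_r=0\}$ is smooth. Indeed it is smooth along $X$, and Bertini's theorem applies at each step away from $X$.

Let $\Dc$ be the normalization of the component of $\rho^{-1}(Y)$ containing $Z$. We may assume that $\Dc\to T$ is smooth. Its fibers are curves of degree at most $d_2\cdots d_r$. The divisor of $F_1$ on $\Dc$ is $Z+E$, where $E$ is effective and does not contain $Z$. We may assume that every component of $E$ dominates $T$. The degree of $E$ over $T$ is at most $D-k<k$. So \emph{no component of $E$ dominates $X$}: otherwise the preimages of the lines $\{t_0\}\times\PP^1$ would cover $X$ by curves of gonality less than $k$.

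Fix a general $t$ and put $V=V_t$. Let $C'$ be a component of the fiber $\Dc_t$ that meets $Z$. It maps birationally onto a curve in $V\cap Y$, of degree $\gamma$ say. Put $\nu=(E\cdot C')/\gamma\ge0$. Then
\begin{equation}\label{kgamma}
k\ \ge\ Z\cdot C'=(d_1-\nu)\gamma .
\end{equation}
The family $\Dc$ gives a splitting $N_{C'/\Vc}=\OO^n\oplus N_{C'/V}$. The differential of $\rho$ embeds this bundle in $N_{C'/\PP^N}$, with cokernel of length $\deg N_{V/\PP^N}|_{C'}=n\gamma$. It induces injections
\[
\OO^n\to N_{C'/Y},\qquad N_{C'/V}\to\textstyle\bigoplus_{j\ge2}\OO_{C'}(d_j).
\]
If their cokernels have lengths $\ell'$ and $\ell$, then $\ell+\ell'=n\gamma$.

We claim that $\ell'\ge E\cdot C'$. Let $x\in C'$ lie on a component $E_0$ of $E$ of multiplicity $a$. Since $t$ is general, $x$ is a general point of $E_0$. Choose local coordinates $(t_1,\dots,t_n,z)$ on $\Dc$ with $E_0=\{z=0\}$, and let $c$ be the order of vanishing of $\partial\rho/\partial z$ along $E_0$. The saturation of $T_{C'}$ is generated by $z^{-c}\,\partial\rho/\partial z$. So $x$ contributes to $\ell'$ the order of the Jacobian of $\Dc\to Y$ along $E_0$, minus $c$.

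The image of $E_0$ is a proper subvariety of $X$, and it is smooth at $\rho(x)$. So there are local coordinates $y_1,\dots,y_{n+1}$ on $Y$ such that $y_1$ defines $X$ and $y_2$ vanishes on the image of $E_0$. On $\Dc$, the function $y_1$ is divisible by $z^a$ and $y_2$ is divisible by $z^{c+1}$. Hence $dy_1\wedge dy_2$ is divisible by $z^{a+c}$. The contribution of $x$ is thus at least $a$, which proves the claim.

It follows that $0\le\ell\le(n-\nu)\gamma$. If $r=1$, then \eqref{kgamma} finishes the proof. If $r\ge2$, write the slopes of $N_{C'/V}$ as $w_2\gamma\le\dots\le w_r\gamma$. By (S1) we have $w_j\le d_j$, and $\sum(d_j-w_j)=\ell/\gamma\le n-\nu$. Inequality \eqref{degprod} in $V\cong\PP^r$ gives
\[
\gamma\ \ge\ w_2\cdots w_r\ \ge\ (d_2-n+\nu)\,d_3\cdots d_r .
\]
Finally,
\[
(d_1-\nu)(d_2-n+\nu)-(d_1-n)d_2=(n-\nu)(d_2-d_1+\nu)\ge0 .
\]
Together with \eqref{kgamma}, this proves part (3). \qed

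\section{Proof of Theorem \ref{irr}}\label{secirr}

Here $s=1$ and we are in case (b). Order the degrees increasingly and put $K=\mfd_r(M)$. We will use the following observation.
\begin{quote}
$(*)$ Let $V\subseteq M$ have pure dimension $r$ and degree at most $K$. If $d_1\gg0$, then every point of $V\cap X$ outside $\Sigma$ is an isolated point of $V\cap X$.
\end{quote}
Otherwise, by Lemma \ref{bezout}, the point would lie on a curve in $X$ of degree $O(D/d_1)$. This contradicts Theorem \ref{lower}.

\subsection{The upper bound}
Fix $\psi\colon M\dra\PP^n$ with general fiber of degree $K$. Outside a fixed proper closed subset $M'$, it is a smooth morphism whose fibers have closures of degree at most $K$. If $X\subseteq M'$, then Lemma \ref{bezout} gives $\deg X\lesssim D/d_1$, which is false for $d_1\gg0$. So $\psi|_X$ is defined. It is generically finite by $(*)$, and its degree is at most $KD$ by Lemma \ref{bezout}.

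\subsection{The lower bound}
Let $\phi\colon X\dra\PP^n$ have degree $k=\irr(X)\le KD$, and let $\Gamma_t$ be its general fiber. We may assume that $\epsilon$ is small in terms of $M$, and in particular that $\epsilon K<1/2$. The preimage of a very general line is an irreducible admissible curve. Apply Theorem \ref{slice} to it, and note that $k'=\lceil k/D\rceil\le K$. For a Zariski dense set of $t$ we obtain a reduced variety $V_t\subseteq M$ of pure dimension $r$ and degree $k'$, which is smooth and transversal to $X$ at every point of $\Gamma_t$. Moreover $k'D-k\le\epsilon KD$.

Such a $V_t$ is unique. A component $V_0$ of $V_t$ contains at most $D\deg V_0$ points of $\Gamma_t$, so every component contains at least $D-\epsilon KD>D/2$ of them. Suppose that $V_t'$ is another such variety and that $V_0\not\subseteq V'_t$. Then $V_0\cap V_t'$ has dimension less than $r$ and total degree at most $K^2$, and it meets $X$ in at least $D/2$ isolated points. This contradicts Lemma \ref{bezout} for $d_1\gg0$.

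The conditions on the pair $(t,V_t)$ are constructible. Hence $t\mapsto V_t$ is a rational map from $\PP^n$ to the Chow variety of $M$. Let $T$ be the closure of its graph, which is birational to $\PP^n$. Let $Z\subseteq X\times T$ be the graph of $\phi$. Let $\Vc\subseteq M\times T$ be the component containing $Z$ of the support of the universal cycle. By transversality, the projection $\rho\colon\Vc\to M$ is \'etale at the general point of $Z$.

Suppose that another component $Z'$ of $\rho^{-1}(X)$ dominates $X$. By $(*)$, a very general point $(x,t)\in Z'$ is isolated in $V_t\cap X$. So $Z'$ has dimension $n$ and dominates $T$. By Lemma \ref{bezout}, its degree over $T$ is at most $k'D-k\le\epsilon KD$. The preimages of lines in $\PP^n$ then give admissible curves of gonality at most $\epsilon KD$. For small $\epsilon$ this contradicts Theorem \ref{lower}.

So a general point of $X$ has a single preimage under $\rho$, and $\rho$ is \'etale there. As $\rho$ is proper, it is birational. The resulting map $M\dra T\dra\PP^n$ has general fiber of degree at most $k'$. Therefore $K\le k'$, and $KD\le(1+\epsilon)k$. \qed

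\section{Proof of Theorem \ref{joint}}\label{secjoint}

Here $M_i=P_i$. The bound $\cg(X_1,\dots,X_s)\ge cD$ is Theorem \ref{lower}.

\begin{proposition}\label{sharpjoint}
Let $\epsilon>0$ and $d\gg0$. Then every admissible curve has gonality at least $(1+\epsilon)^{-s}D$.
\end{proposition}

\begin{proof}
We use induction on $s$. Choose an admissible curve and a pencil on it whose degree $k$ is as small as possible. By minimality, $(f,\pi)$ is birational onto its image. We may assume that $k\le D$. Theorem \ref{slice} gives $h$, $S$ and $k'\ge1$ with $(1+\epsilon)k\ge k'D_h$. This settles the case $s=1$.

Let $s>1$. By \eqref{bez} we have $(H_h^{r_h}\cdot H_i\cdot S)>0$ for every $i$. Taking $i=h$ shows that $S$ is generically finite over its image in $P_h$. By Bertini's theorem, the preimage in $S$ of a very general linear subspace of codimension $r_h$ in $P_h$ is an irreducible curve $C'$. It passes through a very general point of $S$, and it has positive degree with respect to every $H_i$. So its normalization is admissible for the tuple $(X_i)_{i\ne h}$. It carries a pencil of degree $H_0\cdot C'=k'$. By induction $k'\ge(1+\epsilon)^{1-s}D/D_h$, and the result follows.
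\end{proof}

Let $C$ be an admissible curve of genus $g$, and put $X=\prod X_i$. Then $\deg N_{C/X}\le2g-2-K_X\cdot C$. By Lemma \ref{pos} and adjunction,
\[
2g-2\ \ge\ \sum_i\Big(\sum_jd_{ij}-O(1)\Big)\delta_i .
\]
Since $\delta_i\ge\gon(C)$, Proposition \ref{sharpjoint} now gives both asymptotic lower bounds.

For the upper bounds we use fiber products, as in \cite{LM}. Let $C_i\subseteq X_i$ be a general curve section, with a general linear projection $C_i\to\PP^1$. This map has degree $D_i$ and total ramification $D_i\sum_j(d_{ij}-1)$. We may assume that the branch loci are disjoint. The fiber product of the $C_i$ over $\PP^1$ is then smooth and connected. It has a pencil of degree $D$, and its genus $g$ satisfies
\[
2g-2=-2D+D\sum_{i,j}(d_{ij}-1).
\]
These curves cover every $X_i$. \qed

\section{Some applications and examples}\label{examples}

\subsection{Sharpness}
Let $X_0\subseteq\PP^{n+1}$ be a smooth hypersurface of degree $d_1$. Take the cone over $X_0$ in $\PP^{n+r}$, and cut it with general hypersurfaces of degrees $d_2,\dots,d_r$. The result $X$ misses the vertex, so it is smooth, and it is finite of degree $d_2\cdots d_r$ over $X_0$. Hence $\cg(X)\le\cg(X_0)\,d_2\cdots d_r$. For $n\le3$ and $X_0$ very general of large degree, $\cg(X_0)=d_1-n$ (see \cite{BCFS}). So Theorem \ref{smooth}(3) is optimal in these dimensions. In every dimension it is asymptotically optimal, since $\irr(X)\le d_1\cdots d_r$.

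\subsection{Intersections of quadrics}
Inequalities \eqref{partial} and \eqref{econst} remain useful when $d_1\le n$. Let $X$ be a smooth complete intersection of $r\ge n$ quadrics. In Lemma \ref{abel}, let $x$ consist of $2n$ ones followed by $r-n$ twos. We obtain $\cg(X)>2^{r-n}/\mathrm e$.

\subsection{Products and correspondences}
Let the $X_i$ be as in Theorem \ref{joint}. Under a generically finite dominant map from $\prod X_i$ to projective space, the preimage of a very general line is admissible. Comparing with a product of linear projections, we get
\[
\irr(X_1\times\dots\times X_s)\approx\deg X_1\cdots\deg X_s .
\]

Now let $s=2$ and $\dim X_1=\dim X_2$. Consider an irreducible correspondence of degree $a_i$ over $X_i$. Pulling back curve sections of $X_i$ gives $\cg(X_1,X_2)\le a_iD_i$ for $i=1,2$. Since $\corr(X_1,X_2)\le\irr(X_1)\irr(X_2)$ by \cite{LM}, we conclude that $\corr(X_1,X_2)\approx D_1D_2$. For projective ambient spaces, this is the formula of \cite{Ban}, with the unbalanced assumption replaced by the generality of just one of the two varieties.

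\section{Proof of Theorem \ref{vol}}\label{secvol}

\subsection{Counting sections}
By continuity and homogeneity we may assume that $L$ is an ample line bundle. Put $\delta=L\cdot C$. Let $R_a$ be the image of $H^0(W,aL)$ in $H^0(S,aL)$. Then
\[
\dim R_a=(L^{m+1}\cdot S)\frac{a^{m+1}}{(m+1)!}+O(a^m).
\]
Filter $R_a$ by the order of vanishing on $S$ at the generic point of $Z$. A section $\sigma$ of order $j$ has a \emph{leading form}, which is a rational section of $\Sym^jN_S^*\otimes f^*L^a$. Let $E$ be the divisor of degree $\ell$ on $C$ defined by the maximal minors of $(dg_l)$. We claim that the leading form is a regular section of $\Sym^j\big(N_S^*(E)\big)\otimes f^*L^a$.

Let $T_S$ be the kernel of $f^*T_W\to\bigoplus f^*G_l$, so that $N_S^*$ is a subbundle of $T_S^*$. Fix $x\in C$, with local parameter $z$, and let $\ell_x$ be the multiplicity of $E$ at $x$. Trivialize the line bundles near $f(x)$. Choose local coordinates $y_i$ on $W$ such that $\det\partial(g_1,\dots,g_q)/\partial(y_1,\dots,y_q)$ has order exactly $\ell_x$ on $C$. For $b>q$ consider the vector field
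\[
v_b=\det\frac{\partial(g_1,\dots,g_q,\ \cdot\ )}{\partial(y_1,\dots,y_q,y_b)} .
\]
It is regular near $f(x)$ and kills every $g_l$. Its coefficients are maximal minors, and so the sections $z^{-\ell_x}f^*v_b$ form a local frame of $T_S$. Up to a constant, the value of the leading form on $(v_{b_1},\dots,v_{b_j})$ is $f^*(v_{b_1}\cdots v_{b_j}\sigma)$, which is regular at $x$. This proves the claim.

Put $\nu_i=\mu_i(N_S)-\ell>0$. By (S3) and (S4),
\[
\dim R_a\le\sum_{\alpha\in\mathbb N^m,\ \alpha\cdot\nu\le a\delta}(a\delta-\alpha\cdot\nu+1)=\frac{(a\delta)^{m+1}}{(m+1)!\,\nu_1\cdots\nu_m}+O(a^m).
\]
Letting $a\to\infty$ proves the theorem. \qed

\subsection{The case of near equality}
The next result says that a curve for which the slope inequality is nearly sharp is a component of a complete intersection of the expected degrees.

\begin{proposition}\label{near}
Let $W$ be a product of projective spaces of dimension $m+1$, and let $L$ be an ample line bundle on $W$. Let $f\colon C\to W$ be birational onto its image $Z$. Put $\delta=L\cdot C$, and suppose that the slopes $\mu_i$ of $N_{C/W}$ are positive and satisfy
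\[
\delta^{m+1}\le B\,(L^{m+1})\,\mu_1\cdots\mu_m .
\]
Then there are sections $g_l\in H^0(W,a_lL)$, for $1\le l\le m$, that vanish on $Z$, are independent along $Z$, and satisfy
\[
a_l\le c(m,B)\max(1,\mu_l/\delta).
\]
\end{proposition}

\begin{proof}
Suppose that $g_1,\dots,g_q$ have been found, with $0\le q<m$. Define $S$ and $N_S$ as before. Put
\[
w=\max(1,\mu_{q+1}/\delta),\qquad\eta=\frac1{2(m+1)Bw}.
\]

\emph{Step 1: a section of high multiplicity.}
The Harder--Narasimhan subbundle of $N_{C/W}$ with slopes greater than $\mu_{q+1}$ has rank less than $m-q$. So some rational section $\xi$ of $N_S$ does not lie in it. Complete $\xi$ to a basis of the generic fiber of $N_{C/W}$ adapted to the Harder--Narasimhan filtration. Let $y_1,\dots,y_m$ be the dual coordinates, where $y_i$ corresponds to the slope $\mu_i$ and $y_{i_0}$ corresponds to $\xi$. Then $\mu_{i_0}\le w\delta$. By (S3), the monomials $y^\alpha$ form an adapted basis of $\Sym^jN_{C/W}^*$.

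Let $a\gg0$. Suppose that the leading form along $Z$ of every section of $aL$ on $W$ has degree less than $\eta a$ in $y_{i_0}$. Intersect the Harder--Narasimhan filtration with the subsheaf spanned by the corresponding monomials, and apply (S4). This gives
\[
h^0(W,aL)\le\sum_{\alpha_{i_0}<\eta a,\ \alpha\cdot\mu\le a\delta}(a\delta-\alpha\cdot\mu+1)\le\eta a\cdot\frac{(a\delta)^m\mu_{i_0}}{m!\,\mu_1\cdots\mu_m}+O(a^m).
\]
The main term is at most $\eta wB(L^{m+1})a^{m+1}/m!$, which is half the main term of $h^0(W,aL)$. This is a contradiction. So some section of some $aL$ has a leading form, of total degree $j$ say, whose degree $u$ in $y_{i_0}$ is at least $\eta a$.

Fix a general point $p\in Z$. The linear vector fields $\theta$ on the factors of $W$ generate $T_W$, and they act on sections of every line bundle. Each lowers the multiplicity along $Z$ by at most one. Pick a monomial of the leading form at $p$ that contains $y_{i_0}^u$, and differentiate $j-u$ times so as to remove its other variables. We obtain $\sigma\in H^0(W,aL)$ with multiplicity $u$ along $Z$, whose leading form does not vanish on $\xi(p)$. Choose a curve $\gamma\subseteq S$, smooth at $p$, whose tangent vector at $p$ lifts $\xi(p)$. Then $\sigma|_\gamma$ has order exactly $u$ at $p$.

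\emph{Step 2: a section of low degree.}
Let $J$ be the multiplier ideal of $\frac mu\operatorname{div}(\sigma)$. This divisor has multiplicity $m=\operatorname{codim}Z$ along $Z$, so $J\subseteq I_Z$ \cite[Example 9.3.5]{PAG}. By the restriction theorem \cite[\S9.5.A]{PAG}, near $p$ the ideal $J\cdot\OO_\gamma$ contains the multiplier ideal of the restricted divisor, which is $\mathfrak m_p^m$.

Put $b=\lfloor m/\eta\rfloor+1$, so that $b>ma/u$. By Nadel vanishing and Castelnuovo--Mumford regularity \cite[Proposition 9.4.26]{PAG}, the sheaf $J\otimes\OO(K_W+(b+m+1)L)$ is globally generated. Since $-K_W$ is globally generated, so is $J\otimes\OO((b+m+1)L)$. Hence there is $\tau\in H^0(W,(b+m+1)L)$ that vanishes on $Z$ and has order at most $m$ on $\gamma$. The order of $\tau|_S$ along $Z$ is therefore between $1$ and $m$.

\emph{Step 3: lowering the order.}
For linear vector fields $\theta_0,\dots,\theta_q$, consider the operator
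\[
\tau\mapsto\det\big(\theta_ig_1,\dots,\theta_ig_q,\theta_i\tau\big)_{0\le i\le q}.
\]
It raises the degree by $(a_1+\dots+a_q)L$. Near $p$ it induces a first order operator on $S$. The symbols of these operators are vector fields that span the tangent space of $S$ at the general point of $Z$. So as long as the order of $\tau|_S$ along $Z$ is positive, one of them lowers it by exactly one.

After fewer than $m$ steps we reach a section $g_{q+1}$ of order exactly one on $S$ along $Z$. Then $g_1,\dots,g_{q+1}$ are independent along $Z$, and
\[
a_{q+1}\le b+m+1+m(a_1+\dots+a_q).
\]
The required bound follows by induction.
\end{proof}

\section{Proof of Theorems \ref{lower} and \ref{slice}}\label{secslice}

Let $f$ be admissible and let $\pi$ be a pencil of degree $k$. After replacing $C$ by the normalization of the image of $(f,\pi)$, which does not increase $k$, we may assume that $(f,\pi)$ is birational onto its image $Z$. Put
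\[
W=P_1\times\dots\times P_s\times\PP^1,\qquad N=\sum N_i,\qquad\Nc=N_{C/W}.
\]
Let $\mu_1\le\dots\le\mu_N$ be the slopes of $\Nc$.

\subsection{The slopes of the graph}
For $I\ne\emptyset$ put $\Nc_I=N_{C/P_I\times\PP^1}$. The differentials of the equations give a surjection
\begin{equation}\label{surj}
\Nc_I\to\bigoplus_{i\in I}\bigoplus_jf_i^*\OO(d_{ij}).
\end{equation}
By \eqref{seq1} and \eqref{seq2}, its kernel has a filtration whose graded pieces are a line bundle of positive degree, the bundle $N_{C/X_I}$, and the globally generated bundles $f_i^*N_{M_i/P_i}$. So the kernel has rank $\sum_{i\in I}(N_i-r_i)$, and by Lemma \ref{pos} its slopes are at least $-c_0\max_{i\in I}\delta_i$.

Form the list consisting of the numbers $d_{ij}\delta_i$, together with each $\delta_i$ repeated $N_i-r_i$ times. Write it in increasing order as $\lambda_1\le\dots\le\lambda_N$. Then
\begin{equation}\label{lambdaprod}
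\prod\lambda_l=D\prod\delta_i^{N_i}.
\end{equation}

\begin{lemma}\label{slopes}
We have $\mu_l\ge\lambda_l/c_1$ for every $l$, where $c_1=(c_0+1)N$.
\end{lemma}

\begin{proof}
Put $\tau=\mu_l$, and let $Q$ be the Harder--Narasimhan quotient of $\Nc$ that carries the slopes at most $\tau$. It has rank at least $l$. The bundle $f_i^*T_{P_i}$ has slopes at least $\delta_i$, and the sum of these bundles maps generically onto $\Nc$. So $\tau>0$, the set $I=\{i:\delta_i\le\tau\}$ is nonempty, and $\deg Q\le N\tau$. For $i\notin I$ the map $f_i^*T_{P_i}\to Q$ is zero. Hence $Q$ is a quotient of $\Nc_I$.

Suppose that $\lambda_l>c_1\tau$. Then fewer than $l$ entries of the list are at most $c_1\tau$, and these include all the copies of $\delta_i$ with $i\in I$. Consider the slopes of the kernel and of the target of \eqref{surj}. All of them are at least $-c_0\tau$, and any $l$ of them include some $d_{ij}\delta_i>c_1\tau$. By (S2),
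\[
\deg Q>c_1\tau-Nc_0\tau=N\tau,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Take $L=H_0/k+\sum H_i/\delta_i$. Then $L\cdot C=s+1$ and $L^{N+1}\ge k^{-1}\prod\delta_i^{-N_i}$. Theorem \ref{vol}, Lemma \ref{slopes} and \eqref{lambdaprod} give $c_1^{-N}D/k\le(s+1)^{N+1}$.
\end{proof}

\subsection{Equations of the graph}
We now prove Theorem \ref{slice}, so we assume that $k\le BD$. Put $\delta=\delta_h$ and
\[
L=\lceil\delta/k\rceil H_0+\sum_i\lceil\delta/\delta_i\rceil H_i .
\]
Theorem \ref{lower} gives $\delta\ge\gon(C)\gtrsim D\gtrsim k$. Hence $\delta\le L\cdot C\lesssim\delta$. Also $L^{N+1}\ge(\delta/k)\prod(\delta/\delta_i)^{N_i}$, so by \eqref{lambdaprod}
\[
(L^{N+1})\prod\lambda_l\ \ge\ \delta^{N+1}D/k\ \ge\ \delta^{N+1}/B .
\]
By Lemma \ref{slopes}, Proposition \ref{near} applies with a bounded constant. On the other hand, Theorem \ref{vol} gives $(L^{N+1})\prod\mu_l\lesssim\delta^{N+1}$. So $\prod\mu_l\lesssim\prod\lambda_l$. Combining this with Lemma \ref{slopes}, we obtain
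\begin{equation}\label{comparable}
\lambda_l\lesssim\mu_l\lesssim\lambda_l\qquad\text{for every }l .
\end{equation}

Let $r=\sum r_i$ and $R=d^{1/(r+1)}$. At most $r$ of the numbers $\lambda_l/\delta$ exceed $1$. So one of the intervals $(R^t,R^{t+1})$, with $0\le t\le r$, contains none of them. Write this interval as $(A,AR)$, so that $1\le A\le d/R$. Call $F_{ij}$ \emph{large} if $d_{ij}\delta_i\ge AR\delta$, and \emph{small} otherwise. A small equation has $d_{ij}\delta_i\le A\delta$. All the $F_{hj}$ are large.

Let $u$ be the number of large equations. By \eqref{comparable}, for $d\gg0$ the Harder--Narasimhan filtration gives an exact sequence
\[
0\to\Fc\to\Nc\to\Qc\to0,
\]
where $\Fc$ has rank $u$ and slopes $\gtrsim AR\delta$, while $\Qc$ has slopes $\lesssim A\delta$.

Suppose that $g$ is a section of a line bundle $G$ that vanishes on $Z$, with $G\cdot C\lesssim A\delta$. For $d\gg0$, comparing slopes shows that $dg$ vanishes on $\Fc$. We have two collections of such sections.
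\begin{enumerate}[(i)]
\item The first $N-u$ sections given by Proposition \ref{near}. Their differentials form a basis of the generic fiber of $\Qc^*$.
\item The small equations, together with forms of degree $c_0$ that cut out each $M_i$ transversally at the general point of $f_i(C)$. These are independent along $Z$.
\end{enumerate}
Complete (ii) by members of (i) to a system $g_1,\dots,g_{N-u}$ whose differentials form a basis of the generic fiber of $\Qc^*$. Here $g_l$ is a section of a line bundle $G_l$ with $G_l\cdot C\lesssim A\delta$.

\subsection{Transversality}
Let $\Kc$ be the kernel of the surjection $\Nc\to\bigoplus_{\rm large}f_i^*\OO(d_{ij})$. It has rank $N-u$. By the description of the kernel of \eqref{surj}, its slopes are at least $-c_0\delta$.

We claim that $\Kc\to\Qc$ is generically surjective. Let $\Kc'$ be the saturation of its image, so that $\deg\Kc'\ge-Nc_0\delta$. The bundle $\Qc/\Kc'$ is a quotient of $\bigoplus_{\rm large}f_i^*\OO(d_{ij})$. If it is nonzero, then $\deg\Qc\ge AR\delta-Nc_0\delta$. For $d\gg0$ this contradicts $\deg\Qc\lesssim A\delta$.

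Since $\Kc$ and $\Qc$ have the same rank, it follows that $\Kc\cap\Fc=0$. Therefore the differentials of the $g_l$ and of the large equations define an injection of bundles of rank $N$,
\[
\Theta\colon\Nc\to\bigoplus_lG_l|_C\ \oplus\ \bigoplus_{\rm large}f_i^*\OO(d_{ij}).
\]
Its cokernel has length
\[
\ell_0=\sum_lG_l\cdot C-\deg\Kc\ \lesssim\ A\delta\ \le\ d\delta/R .
\]

Omit the $r_h$ equations $F_{hj}$ from this system. Let $S$, $N_S$ and $\ell$ be associated with the remaining equations, as in Theorem \ref{vol}. Then $\dim S=r_h+1$, and part (1) of Theorem \ref{slice} holds. The remaining equations include local equations for every $M_i$ and for every $X_i$ with $i\ne h$. So $S$ lies in the required product.

\subsection{The degree of the slice}
Let $\Theta'$ be the map defined by the remaining equations. There is an exact sequence
\[
0\to N_S\to\bigoplus_jf_h^*\OO(d_{hj})\to\coker\Theta\to\coker\Theta'\to0 .
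\]
So $N_S$ has colength $\ell_0-\ell$ in $\bigoplus_jf_h^*\OO(d_{hj})$. By (S1), $\mu_j(N_S)-\ell\ge d_{hj}\delta-\ell_0$. Writing $m=r_h$, we get
\[
\prod_{j=1}^m\big(\mu_j(N_S)-\ell\big)\ \ge\ (1-\eta)D_h\delta^m,\qquad\text{where }0<\eta\lesssim1/R .
\]
By \eqref{bez} we have $k\le k'D_h$ and $\delta\le D_h(H_h^{m+1}\cdot S)$.

Apply Theorem \ref{vol} on $S$ to the nef class $H_h+x\frac\delta kH_0$, where $x>0$. Its degree on $C$ is $(1+x)\delta$. Its top self-intersection on $S$ is
\[
(H_h^{m+1}\cdot S)+(m+1)x\frac\delta k\,k' .
\]
Dividing the resulting inequality by $\delta^{m+1}$ gives
\[
(1-\eta)\Big(1+(m+1)\,x\,\frac{k'D_h}k\Big)\ \le\ (1+x)^{m+1}.
\]
Taking $x=\sqrt\eta$ yields $k'D_h/k\le1+O(\sqrt\eta)$. Since $\eta\to0$ as $d\to\infty$, this proves Theorem \ref{slice}. \qed

\section{Usage of smoothness and of characteristic zero}\label{hyp}

Smoothness of $X$ enters through \eqref{seq1}: the differentials of the equations must be independent at \emph{every} point of the curve. A single singular point is enough to destroy the conclusion, since the cone over a smooth complete intersection is covered by lines. Some generality is needed in Theorem \ref{joint}, because $\cg(X,X)=\cg(X)$. We use it only in Lemma \ref{pos}.

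Characteristic zero is needed for generic smoothness in Lemma \ref{pos}, for (S3), and for the vanishing theorem and the differentiation in Proposition \ref{near}. The gonality bounds of Theorem \ref{smooth} fail in characteristic $p>2$, since the smooth Fermat surface of degree $p^a+1$ is unirational \cite{Shi}.

\end{document}
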